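\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\oZ}{\overline{\Z}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Ah}{{\mathcal A}}
\newcommand{\Bh}{{\mathcal B}}
\newcommand{\Eh}{{\mathcal E}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\hO}{\widehat{\Oh}}
\newcommand{\Rh}{{\mathcal R}}
\newcommand{\Yh}{{\mathcal Y}}
\newcommand{\emm}{{\mathfrak{m}}}
\newcommand{\eo}{\mathfrak{o}}
\newcommand{\eh}{\mathfrak{h}}
\newcommand{\eY}{{\mathfrak Y}}
\newcommand{\eZ}{{\mathfrak Z}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\te}{\tilde{e}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

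\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent {\bf Proof}}{\mbox{}\hspace*{\fill} $\Box$\medskip}

\begin{document}
\title{Representations with vanishing Higgs field on $p$-adic varieties, a characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The characterization}
\label{sec:1}

The Narasimhan--Seshadri theorem matches polystable bundles of degree zero on a compact Riemann surface with unitary representations of its fundamental group. On a $p$-adic curve, Deninger and Werner \cite{DW2}, \cite{DW3} attached a representation $\rho_{E,x}$ to every bundle $E$ of degree zero with potentially strongly semistable reduction. See \cite{W} for higher dimensions and \cite{F}, \cite{H} for Higgs bundles. A $p$-adic counterpart of unitarity has been missing, and in \cite{DK} this is singled out as one of the two basic open problems of the subject. The other one, to decide which bundles occur, is not treated here, cf.\ \cite{XZ}.

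Let $\eo$ be the valuation ring of $\C_p$, with maximal ideal $\emm$ and residue field $k$. Fix a smooth proper connected variety $X$ over $\oQ_p$ and a point $x \in X(\oQ_p)$, and put $\Gamma = \pi_1(X,x)$. By a representation we mean a continuous homomorphism $\rho : \Gamma \to \GL_r(\C_p)$. It defines a vector bundle $V_\rho$ on the pro-\'etale site of the rigid space $X^{\mathrm{an}}$ over $\C_p$, and $V_\rho$ carries a canonical Higgs field $\theta_\rho$. One has $\theta_\rho = 0$ if and only if $V_\rho$ is the pullback $\nu^* E$ of a vector bundle $E$ on $X_{\C_p}$. In this case $\rho$ corresponds to $(E,0)$ under the $p$-adic Simpson correspondence. For a curve of genus at least two, the representations with $\theta_\rho = 0$ are exactly the $\rho_{E,x}$, by \cite{X1} and \cite{X2}.

In this paper we characterize the representations with $\theta_\rho = 0$ in terms of the Galois action on $\Gamma$ alone. We then determine which of them come from the special fibre.

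The pair $(X,x)$ is defined over a finite extension $K$ of $\Q_p$, so that the absolute Galois group $G_K$ acts on $\Gamma$ by automorphisms $\sigma_*$. We call $\rho$ {\it equivariant} if
\begin{equation} \label{eq:1}
\rho(\sigma_* \gamma) = \sigma(\rho(\gamma))
\end{equation}
for all $\gamma \in \Gamma$ and all $\sigma$ in some open subgroup of $G_K$.

There is also an infinitesimal condition. After conjugation by a matrix over $\oQ_p$, any representation satisfies
\begin{equation} \label{eq:2}
\rho(\Gamma) \subset \GL_r(\eo) \quad \mbox{and} \quad \rho(H) \subset 1 + p^7 M_r(\eo)
\end{equation}
for some open characteristic subgroup $H$ of $\Gamma$. The exponent $7$ is merely convenient. The representations satisfying \eqref{eq:2} are the $\C_p$-valued points of an affinoid $\Rh = \mathrm{Sp}\, \Ah$ over $\Q_p$, on which $G_K$ acts through its action on $\Gamma$. By \cite{Se2} the Galois representation $\Ah$ has a Sen operator
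\[
\Theta : \Ah \hotimes \C_p \longrightarrow \Ah \hotimes \C_p \; .
\]
The details are given in section \ref{sec:3}. Our main result is this:

\begin{theorem} \label{t1}
For a representation $\rho$, normalized as in \eqref{eq:2}, the following conditions are equivalent.\\
{\bf 1} The Higgs field $\theta_\rho$ vanishes.\\
{\bf 2} $\rho$ is a uniform limit of equivariant representations.\\
{\bf 3} $\rho$ is a zero of the Sen operator: $(\Theta w)(\rho) = 0$ for all $w \in \Ah \hotimes \C_p$.

Moreover, $\rho$ is conjugate to an equivariant representation if and only if $V_\rho \cong \nu^* E$ for a vector bundle $E$ which is defined over $\oQ_p$.
\end{theorem}

We call a representation {\it unitary} if it satisfies {\bf 2}. For a curve of genus at least two, the essential image of the functor $E \mapsto \rho_{E,x}$ thus consists of the unitary representations.

For characters on curves the equivalence of {\bf 1} and {\bf 2} goes back to \cite{DW1}, see the discussion in \cite{DK}. In higher rank, Deninger and Kamlesh \cite{DK} showed on curves that $\theta_\rho = 0$ if \eqref{eq:1} holds up to conjugation, provided that the associated bundle is \'etale-stable, or that it is stable and $\rho$ is small. They suggested that under these hypotheses a condition like {\bf 2} might be necessary as well as sufficient. Theorem \ref{t1} confirms this, in any dimension and with no hypothesis on the bundle. In this generality it is essential that \eqref{eq:1} is an equality. The Tate module of a non-isotrivial abelian scheme over $X$ satisfies \eqref{eq:1} up to conjugation, but its Higgs field is given by the Kodaira--Spencer map, cf.\ \cite{LZ}.

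We turn to the special fibre. Deninger proved in \cite{D} that for a bundle with strongly semistable reduction on a model of a curve, $\rho_{E,x}$ modulo $\emm$ factors over the specialization map. He also showed that $\rho_{E,x}$ itself need not do so. For coefficients in $\Q_p$ we prove that, up to a finite \'etale covering, the Higgs field is the only obstruction. This needs neither properness nor a Galois action. A representation is called trivial on a connected space $U$ if its pullback to $\pi_1(U)$ is trivial.

\begin{theorem} \label{t2}
Let $Y$ be a smooth, connected, quasi-compact and separated rigid space over a complete algebraically closed extension $C$ of $\Q_p$ with residue field $k$. There is a formal model $\eY$ of $Y$ such that for every $r$ and every continuous homomorphism $\rho : \pi_1(Y) \to 1 + p^7 M_r(\Z_p)$ the following are equivalent.\\
{\bf 1} $\theta_\rho = 0$.\\
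{\bf 2} $\rho$ is trivial on some non-empty connected open subset of $Y$.\\
{\bf 3} $\rho$ factors over the specialization map $\pi_1(Y) \to \pi_1(\eY_k)$.

If $Y$ has a strictly semistable model, this model can be taken for $\eY$.
\end{theorem}

This is a geometric version of Sen's theorem \cite{Se1} that a $p$-adic Galois representation with zero Sen operator has finite inertia. The corresponding statement on Lie algebras is Corollary \ref{t12}. The generalizations of Sen's theorem by Ohkubo \cite{O} and He \cite{He} concern representations of arithmetic Galois or fundamental groups over a discretely valued field, and they involve the arithmetic Sen operator as well.

Call a representation of $\Gamma$ {\it potentially unramified} if there are a connected finite \'etale covering $Y \to X$ and a proper flat finitely presented model $\Yh$ of $Y$ over $\oZ_p$ such that the restriction to $\pi_1(Y)$ factors over $\pi_1(\Yh_k)$. A complex representation with entries in the integers of a number field has finite image if and only if all its Galois conjugates can be made unitary. Theorems \ref{t1} and \ref{t2} give the following $p$-adic analogue.

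\begin{theorem} \label{t3}
For a representation $\rho : \Gamma \to \GL_r(\C_p)$ the following are equivalent.\\
{\bf 1} $\rho$ is potentially unramified.\\
{\bf 2} $\rho$ is trivial on some non-empty connected open subset of $X^{\mathrm{an}}$.\\
{\bf 3} $\tau \circ \rho$ is unitary for every $\tau \in G_{\Q_p}$.
\end{theorem}

Example \ref{t13} shows that the conjugates in {\bf 3} are needed, and that unitarity cannot be read off from the image of $\rho$.

\section{Higgs fields on tori}
\label{sec:2}

Here we gather the local facts on which the proofs rest. In this section and in section \ref{sec:4}, the letters $\eo$, $\emm$, $k$ refer to a field $C$ as in theorem \ref{t2}. We normalize $|p| = 1/p$ and fix compatible primitive roots of unity $\zeta_{p^n}$.

Let $Y$ be a smooth connected rigid space over $C$ and let $\rho : \pi_1(Y) \to \GL_r(C)$ be continuous. On the universal pro-finite \'etale covering of $Y$, the $\hO$-module $V_\rho$ has a basis $e$ with $\gamma e = e \rho(\gamma)$. The Higgs field $\theta_\rho : V_\rho \to V_\rho \otimes \Omega^1_Y(-1)$ has the following properties, see \cite{RC} Theorem 1.0.3 and \cite{H} Theorem 4.8.

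\noindent {\bf a} It is functorial in $\rho$ and compatible with pullback along morphisms of smooth rigid spaces.\\
{\bf b} It vanishes if and only if $V_\rho \cong \nu^* E$ for a vector bundle $E$ on $Y$.\\
{\bf c} Locally on $Y$, and after passage to a pro-\'etale covering, $(V_\rho, \theta_\rho)$ is isomorphic to the pullback of an ordinary Higgs bundle on an \'etale chart. In particular $\theta_\rho = 0$ as soon as $\theta_\rho$ vanishes at the $C$-valued points of a non-empty open set.

We need the explicit form of {\bf c} on the torus $\T^d = \{ |T_1| = \ldots = |T_d| = 1 \}$. Put $R = \eo \langle T_1^{\pm 1}, \ldots , T_d^{\pm 1} \rangle$ and $\Delta = \pi_1(\T^d)$. Let $S$ be the ring of sections of $\hO^+$ on the universal covering. A unit $f$ of $R$ has a Kummer character $\kappa_f : \Delta \to \Z_p$, defined by $g(f^{1/p^n}) = \zeta_{p^n}^{\kappa_f(g)} f^{1/p^n}$. We write $\kappa_i = \kappa_{T_i}$.

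\noindent {\bf d} If $\rho : \Delta \to \GL_r(\eo)$ is close enough to $1$, then by \cite{F} there are $M \in \GL_r(S)$ and commuting matrices $A_i \in p^5 M_r(R)$ with
\begin{equation} \label{eq:3}
M \rho(g) \, g(M)^{-1} = \exp \Big( \sum_i \kappa_i(g) A_i \Big) \quad \mbox{for } g \in \Delta \; .
\end{equation}
For any such $M$ and $A_i$ we have $\theta_\rho = \sum_i M^{-1} A_i M \, dT_i / T_i$, up to a universal sign.

In the next two lemmas $d = 1$ and we drop the index $i$. They are quantitative forms of well-known steps in Faltings' theory.

\begin{lemma} \label{t4}
For $m \ge 1$ the map $R/p^m \to H^1(\Delta, S/p^m)$, $a \mapsto a \kappa$, is injective and its cokernel is killed by $p^2$. For $f \in R^\times$ we have $p^2 \kappa_f = p^2 (T f'/f) \, \kappa$ in $H^1(\Delta, S/p^m)$.
\end{lemma}

\begin{proof}
Let $R_\infty = \eo \langle T^{\pm 1/p^\infty} \rangle$. By almost purity, the kernel and the cokernel of $H^1(\Z_p, R_\infty/p^m) \to H^1(\Delta, S/p^m)$ are killed by $\emm$. The module $R_\infty/p^m$ is the direct sum of the $T^\alpha R/p^m$ for $\alpha \in \Z[1/p] \cap [0,1)$. The summand $\alpha = 0$ contributes $(R/p^m) \kappa$, which has no $\emm$-torsion. On every other summand a generator of $\Z_p$ acts by a root of unity $\ne 1$, so that its cohomology is killed by $p$. This proves the first assertion.

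By \cite{Sch2} Lemma 3.24, the cocycle $u = \kappa_f - (Tf'/f) \kappa$ is a coboundary in $S[1/p]$. Hence $p^N u$ is a coboundary in $S$ for some $N$. Write $p^2 u = a \kappa$ in $H^1(\Delta, S/p^{m+N})$. Injectivity gives $p^N a = 0$ in $R/p^{m+N}$, and so $a$ is divisible by $p^m$.
\end{proof}

\begin{lemma} \label{t5}
Let $n \ge 7$ and let $z : \Delta \to 1 + p^n M_r(S)$ be a continuous cocycle. There are $M \in 1 + p^{n-2} M_r(S)$ and $A \in p^{n-2} M_r(R)$ with $M z(g) g(M)^{-1} = \exp(\kappa(g) A)$.
\end{lemma}

\begin{proof}
Suppose that $z(g) = \exp(\kappa(g) A) + p^m y(g)$ with $m \ge n$, $A \in p^{n-2} M_r(R)$ and $y(g) \in M_r(S)$. At the start this holds with $m = n$ and $A = 0$. Then $y$ is an additive cocycle modulo $p^3$. Lemma \ref{t4} gives $A' \in M_r(R)$ and $B \in M_r(S)$ with $p^2 y(g) \equiv \kappa(g) A' + gB - B \bmod p^3$. For $M' = 1 + p^{m-2} B$ we get modulo $p^{m+1}$
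\[
M' z(g) g(M')^{-1} \equiv \exp(\kappa(g) A) + p^{m-2} \kappa(g) A' \equiv \exp \big( \kappa(g) (A + p^{m-2} A') \big) \; .
\]
Iterate and pass to the limit.
\end{proof}

\begin{prop} \label{t6}
If representations $\rho_j$ of $\pi_1(Y)$ with $\theta_{\rho_j} = 0$ converge uniformly to $\rho$, then $\theta_\rho = 0$.
\end{prop}

\begin{proof}
A finite \'etale covering splits near any $C$-valued point. So every tangent direction of $Y$ comes from a morphism $\T^1 \to Y$ along which $\rho \equiv 1 \bmod p^7$. By {\bf a} and {\bf c} we may assume that $Y = \T^1$ and that this congruence holds. Given $m \ge 7$, choose $j$ with $\rho_j \equiv \rho \bmod p^m$. By Lemma \ref{t5} and {\bf d} there is $M_j \in \GL_r(S)$ with $M_j \rho_j(g) g(M_j)^{-1} = 1$. The cocycle $M_j \rho(g) g(M_j)^{-1}$ is then congruent to $1$ modulo $p^m$. Applying Lemma \ref{t5} to it, we obtain \eqref{eq:3} with $A \in p^{m-2} M_r(R)$. Thus $\theta_\rho \in p^{m-2} M_r(S) \, dT/T$ for every $m$.
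\end{proof}

We will also use the following observation, in which $C = \C_p$.

\begin{lemma} \label{t7}
Let $Z \subset \eo^N$ be the set of points of a closed analytic subset of the unit polydisc. If $Z$ is stable under an open subgroup of $G_{\Q_p}$, then $Z \cap \oZ_p^N$ is dense in $Z$.
\end{lemma}

\begin{proof}
Intersecting with small polydiscs with algebraic centres, we see that it suffices to find one algebraic point when $Z \ne \emptyset$. If $Z$ is finite, its points have finite orbits and are algebraic by the theorem of Ax--Sen--Tate. Otherwise some coordinate has non-zero differential at a smooth point of the reduced space $Z$. Its set of values then contains a disc, hence an algebraic number. The fibre over this number satisfies the hypotheses with $N-1$ in place of $N$, and we conclude by induction.
\end{proof}

\section{Proof of theorem \ref{t1}}
\label{sec:3}

Let $\chi$ be the cyclotomic character. As in \cite{DK}, the Higgs field will vanish because of Tate's theorem \cite{Ta} that $\C_p(-1)$ has no invariants. We apply it to the leading Taylor coefficient of $\theta_\rho$ at the base point, and this is why no stability is needed.

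\begin{prop} \label{t8}
If $\rho$ is equivariant, then $\theta_\rho = 0$.
\end{prop}

\begin{proof}
We may assume that \eqref{eq:1} holds for all $\sigma \in G_K$. Choose an open neighbourhood of $x$ which is isomorphic over $K$ to $\T^d$, with $x = (1, \ldots , 1)$, and so small that {\bf d} applies. The group $G_K$ acts on the universal covering of $\T^d$, fixing a point $\tx$ above $x$. It therefore acts on $S$ and on $\Delta$. The map $\Delta \to \Gamma$ is equivariant, and $\kappa_i(\sigma_* g) = \chi(\sigma) \kappa_i(g)$.

Apply $\sigma$ to \eqref{eq:3} and use \eqref{eq:1}. We find that \eqref{eq:3} also holds for $\sigma(M)$ and the matrices $\chi(\sigma)^{-1} \sigma(A_i)$. Comparing the two resulting formulas for $\theta_\rho$ gives
\begin{equation} \label{eq:4}
\sigma(A_i) P = \chi(\sigma) P A_i \quad \mbox{where } P = \sigma(M) M^{-1} \; .
\end{equation}
Assume that $A_i \ne 0$. Let $B$ be the lowest non-zero homogeneous term of its Taylor series at $x$, of degree $m$ say. For $v \in \Z_p^d$ consider the $K$-rational points $y_j = x + p^j v$. The matrix $P$ is a uniform limit of analytic matrices on finite \'etale coverings, and each of these coverings splits near $x$. Hence the $y_j$ have lifts $\tilde{y}_j$ with $P(\tilde{y}_j) \to P(\tx)$. Evaluate \eqref{eq:4} at $\tilde{y}_j$, divide by $p^{jm}$ and let $j \to \infty$. This gives
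\[
\sigma(B(v)) P(\tx) = \chi(\sigma) P(\tx) B(v) \; .
\]
Since $P(\tx) = \sigma(M(\tx)) M(\tx)^{-1}$, the matrix $Q = M(\tx)^{-1} B(v) M(\tx)$ over $\C_p$ satisfies $\sigma(Q) = \chi(\sigma) Q$ for all $\sigma \in G_K$. By Tate's theorem $Q = 0$. So the polynomial $B$ vanishes on $\Z_p^d$, a contradiction. Thus $\theta_\rho$ vanishes on $\T^d$, and by {\bf c} it vanishes everywhere.
\end{proof}

Together with Proposition \ref{t6} this shows that {\bf 2} implies {\bf 1}.

\medskip

{\it We now prove that {\bf 1} implies {\bf 2}.} We move the bundle to a nearby one defined over $\oQ_p$ and check that the representation moves only a little. For the lifting argument and the underlying openness property compare \cite{W} and \cite{HX}.

Let $\tX = \varprojlim X_i$ be the universal pro-finite \'etale covering of $X^{\mathrm{an}}$, with base point $\tx$. Apply the primitive comparison theorem, \cite{Sch1} Theorem 5.1, to the $X_i$. Since $\varinjlim H^1(X_i, \Z/p^n) = 0$, we get
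\begin{equation} \label{eq:5}
H^0(\tX, \hO^+) = \eo \quad \mbox{and} \quad \emm \, H^1(\tX, \hO^+/p^n) = 0 \; .
\end{equation}
Let $V^+ \subset V_\rho$ be the $\hO^+$-lattice spanned over $\tX$ by the basis $e$. By {\bf b} and GAGA we have $V_\rho = \nu^* E$ for a vector bundle $E$ on $X_{\C_p}$. Spreading out gives a smooth affine $\oQ_p$-variety $\Lambda$, a vector bundle $\Eh$ on $X \times \Lambda$ and a point $\lambda_0 \in \Lambda(\C_p)$ with $\Eh_{\lambda_0} = E$.

Cover $X^{\mathrm{an}}$ by finitely many affinoids $U_a$ on which $E$ is free. For a small enough closed ball $\Lambda'$ around $\lambda_0$, bases of $E$ on the $U_a$ extend to bases of $\Eh$ on the $U_a \times \Lambda'$. For $\lambda \in \Lambda'$ these bases define isomorphisms $\psi_a : E|_{U_a} \to \Eh_\lambda|_{U_a}$. The automorphisms $\psi_b^{-1} \psi_a$ of $E$ on $U_a \cap U_b$ tend uniformly to $1$ as $\lambda \to \lambda_0$. By quasi-compactness, $V^+$ is commensurable on $U_a$ with the lattice spanned by the chosen basis.

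Fix $m \ge 3$. Since $\Lambda(\oQ_p)$ is dense in $\Lambda(\C_p)$, we can find $\lambda \in \Lambda(\oQ_p)$ such that all $\psi_b^{-1} \psi_a$ preserve $V^+$ and are the identity on $V^+/p^m$. The lattices $\psi_a(V^+)$ then glue to a locally free lattice $W^+ \subset \nu^* \Eh_\lambda$, and the $\psi_a$ glue to an isomorphism $V^+/p^m \cong W^+/p^m$. Thus $W^+/p^m$ has a basis $e_m$ over $\tX$ with $\gamma e_m = e_m \rho(\gamma)$.

Suppose that $e_n$ is a basis of $W^+/p^n$ over $\tX$ for some $n \ge m$. The obstructions to lifting its members modulo $p^{n+2}$ lie in $H^1(\tX, W^+/p^2)$, which is killed by $p$ according to \eqref{eq:5}. So $p e_n$ lifts modulo $p^{n+2}$. Dividing the lift by $p$, we get a basis $e_{n+1}$ of $W^+/p^{n+1}$ with $e_{n+1} \equiv e_n \bmod p^{n-1}$. In the limit we obtain a basis $\te$ of $W^+$ over $\tX$ with $\te \equiv e_m \bmod p^{m-1}$. By \eqref{eq:5} there is a homomorphism $\rho' : \Gamma \to \GL_r(\eo)$ with
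\begin{equation} \label{eq:6}
\gamma \te = \te \rho'(\gamma) \; ,
\end{equation}
and we have $\rho' \equiv \rho \bmod p^{m-1}$. It is continuous, because $\te$ modulo any power of $p$ is defined over some $X_i$.

Multiplying $\te$ by a matrix in $1 + p^m M_r(\eo)$, we can arrange that the basis $\te(\tx)$ of the fibre of $\Eh_\lambda$ at $x$ is defined over $\oQ_p$. The bundle $\Eh_\lambda$ and this basis are then defined over a finite extension $L$ of $K$. The group $G_L$ acts on $\tX$ fixing $\tx$, and it acts semilinearly on $H^0(\tX, \nu^* \Eh_\lambda) = \te \, \C_p^r$. Evaluation at $\tx$ is equivariant and injective on this space. Hence $G_L$ fixes $\te$. Applying $\sigma \in G_L$ to \eqref{eq:6} yields $\rho'(\sigma_* \gamma) = \sigma(\rho'(\gamma))$. As $m$ was arbitrary, {\bf 2} follows.

The last paragraph also shows that $\rho$ is conjugate to an equivariant representation if $E$ itself is defined over $\oQ_p$. Conversely let $\rho$ be equivariant. Then $V_\rho = \nu^* E$ by Proposition \ref{t8}, and $E = \nu_* V_\rho$ is isomorphic to its conjugates under an open subgroup of $G_K$. The set of $\lambda \in \Lambda(\C_p)$ with $\Eh_\lambda \cong E$ is therefore non-empty, constructible and stable under an open subgroup. By Lemma \ref{t7} the algebraic points are dense in its Zariski closure, so it contains one of them. This proves the final assertion of the theorem.

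\medskip

{\it It remains to compare {\bf 2} and {\bf 3}.} We first construct $\Ah$ and $\Theta$. Consider the functor on $p$-adically complete flat $\Z_p$-algebras which sends $B$ to the set of continuous homomorphisms $\rho : \Gamma \to \GL_r(B)$ with $\rho(H) \subset 1 + p^7 M_r(B)$. Choose representatives $c_i$ for $\Gamma/H$ and finitely many topological generators $h_j$ of $H$. Take the entries of $\rho(c_i)^{\pm 1}$ and of $p^{-7}(\rho(h_j) - 1)$ as variables and impose the relations of $\Gamma$. This represents the functor by a flat quotient $\Ah^+$ of a ring of restricted power series over $\Z_p$. We put $\Ah = \Ah^+[1/p]$. Convergence in $\Rh(\C_p)$ is the same as uniform convergence on $\Gamma$.

If $\rho^u$ is the universal representation, $G_K$ acts on $\Ah^+$ by $\sigma(\rho^u(\gamma)) = \rho^u(\sigma_* \gamma)$. Modulo $p^{m+7}$, the representation $\rho^u$ factors over a finite characteristic quotient of $\Gamma$. Hence an open subgroup of $G_K$ acts trivially on $\Ah^+/p^m$. The action is thus a continuous homomorphism $\alpha : G_K \to \Bh^\times$, where $\Bh$ is the Banach algebra of bounded operators on $\Ah$. For any continuous homomorphism into the units of a Banach algebra, Sen \cite{Se2} provides a finite extension $L/K$ and elements $M \in (\Bh \hotimes \C_p)^\times$ and $\varphi \in \Bh \otimes L$ with
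\[
M^{-1} \alpha(\sigma) \sigma(M) = \exp(\varphi \log \chi(\sigma)) \quad \mbox{for } \sigma \in G_L \; .
\]
The Sen operator is $\Theta = M \varphi M^{-1}$. Let $G_L$ act diagonally on $\Ah \hotimes \C_p$ and put $D = M(\Ah \otimes L)$. Then $D$ is stable under $\Theta$ and $G_L$, its $\C_p$-span is dense, and
\begin{equation} \label{eq:7}
\sigma w = \exp(\Theta \log \chi(\sigma)) \, w \quad \mbox{for } w \in D , \ \sigma \in G_L \; .
\end{equation}
A point $\rho$ satisfies \eqref{eq:1} for a given $\sigma$ if and only if $(\sigma w)(\rho) = \sigma(w(\rho))$ for all $w \in \Ah \hotimes \C_p$.

Let $\rho \in \Rh(\C_p)$ be equivariant, for $G_L$ say, after enlarging $L$. For $w \in D$ put $a = w(\rho)$ and $b = (\Theta w)(\rho)$. By \eqref{eq:7}, both lie in the completion of $L(\mu_{p^\infty})$, and $b$ is the limit of $(\sigma a - a)/\log \chi(\sigma)$ as $\chi(\sigma) \to 1$. Tate's normalized traces $t_n$ to $L(\mu_{p^n})$ are continuous and equivariant, and $t_n(a)$ has a finite orbit. Hence $t_n(b) = 0$ for all large $n$, and $b = \lim t_n(b) = 0$. By density $\rho$ satisfies {\bf 3}. Since {\bf 3} is a closed condition and \eqref{eq:2} an open one, {\bf 2} implies {\bf 3}.

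Conversely, let $I$ be the ideal of $\Ah \hotimes \C_p$ generated by $\Theta(D)$. It is closed and stable under $G_L$, and its zero set $Z$ is the set of points satisfying {\bf 3}. By \eqref{eq:7} the image of $D$ in the affinoid algebra $(\Ah \hotimes \C_p)/I$ consists of invariants. Its $\oQ_p$-span is dense, and a small perturbation of a system of affinoid generators is again such a system. So this algebra has affinoid generators $f_1, \ldots , f_N$ which are fixed by an open subgroup of $G_L$. They embed $Z$ as a closed analytic subset in the unit polydisc. The action $\rho \mapsto \sigma \circ \rho \circ \sigma_*^{-1}$ of the open subgroup becomes the usual action on coordinates. Points with algebraic coordinates are therefore equivariant representations, and by Lemma \ref{t7} they are dense in $Z$. This finishes the proof of theorem \ref{t1}.

\section{Proof of theorem \ref{t2}}
\label{sec:4}

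Put $G = 1 + p^7 M_r(\Z_p)$. This is a torsion-free pro-$p$ group. We show in turn that a homomorphism to $G$ with vanishing Higgs field is trivial on small discs, on open discs and on open polyannuli. Only the first step uses that the coefficients are in $\Z_p$.

\begin{lemma} \label{t9}
Let $U$ be the closed unit disc and let $\rho : \pi_1(U) \to G$ be continuous with $\theta_\rho = 0$. Then $\rho$ is trivial on the disc $|T| \le |p|^{1/p}$.
\end{lemma}

\begin{proof}
We claim that if $\rho \equiv 1 \bmod p^n$ with $n \ge 7$, then $\rho \equiv 1 \bmod p^{n+1}$ on the disc $|T| \le |p|^{\varepsilon}$, where $\varepsilon = p^{5-n}$. The lemma follows by rescaling and iterating, because $\sum_{n \ge 7} p^{5-n} \le 1/p$.

Write $\rho = 1 + p^n \psi$. Modulo $p^n$, each entry of $\psi$ is a homomorphism $\pi_1(U) \to \Z/p^n$. By Kummer theory it is the Kummer character of a unit $f$ on $U$, and we may take $f(0) = 1$.

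Restrict to $\T^1 \subset U$. By Lemma \ref{t5} and {\bf d} there is $M = 1 + p^{n-2} N$ with $N \in M_r(S)$ and $g(M) = M \rho(g)$. Hence
\[
gN - N = p^2 M \psi(g) \equiv p^2 \psi(g) \bmod p^n \; .
\]
So $p^2 \kappa_f = 0$ in $H^1(\Delta, S/p^n)$, and Lemma \ref{t4} gives $Tf'/f \in p^{n-2} R$. If $\log f = \sum_{j \ge 1} b_j T^j$, this says that $j b_j \in p^{n-2} \eo$, whence $|b_j| \le j p^{2-n}$. For all $j$ we have $j p^{-\varepsilon j} \le 1/\varepsilon$. On $|T| \le |p|^\varepsilon$ the norm of $\log f$ is therefore at most $p^{2-n}/\varepsilon = p^{-3}$. Thus $\exp(p^{-1} \log f)$ converges there and is a $p$-th root of $f$. This means that $\psi \equiv 0 \bmod p$ on that disc.
\end{proof}

To enlarge the radius we borrow the method of Frobenius antecedents from the theory of $p$-adic differential equations \cite{CD}.

\begin{prop} \label{t10}
Let $U$ be an open disc and let $\rho : \pi_1(U) \to G$ be continuous with $\theta_\rho = 0$. Then $\rho$ is trivial.
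\end{prop}

\begin{proof}
Every closed subdisc of $U$ lies in a residue disc of some copy of $\T^1$ inside $U$. So it suffices to show that any $\rho : \pi_1(\T^1) \to G$ with $\theta_\rho = 0$ is trivial on all discs of radius $< 1$ in $\T^1$.

Choose $s \in |C^\times|$ with $|p|^{1/(p-1)} < s < |p|^{1/p}$. By Lemma \ref{t9}, every such $\rho$ is trivial on all closed discs of radius $s$ in $\T^1$. View $\rho$ as a compatible system of torsors $Y_n \to \T^1$ under the reductions of $G$ modulo $p^n$. Since $Y_n$ splits over these discs, Cauchy's estimate gives $\| h^{(j)}/j! \| \le s^{-j} \| h \|$ for $h \in \Oh(Y_n)$. Here we use the supremum norm and differentiate with respect to $T$. For $\zeta \in \mu_p$ we have $|\zeta - 1| < s$, so the series
\[
\zeta^* h = \sum_{j \ge 0} \big( (\zeta - 1) T \big)^j \, h^{(j)}/j!
\]
converges in $\Oh(Y_n)$. Its value at a point $y$ above $a \in \T^1$ is the value of $h$ at the point above $\zeta a$ which lies on the same sheet as $y$. This description shows that we have lifted the action of $\mu_p$ on $\T^1$ to an action on $Y_n$, which commutes with $G$ and with the transition maps.

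The system $(Y_n)$ therefore descends along the $\mu_p$-torsor $\Phi : \T^1 \to \T^1$, $T \mapsto T^p$. In other words $\rho \cong \Phi^* \rho_1$ for some $\rho_1 : \pi_1(\T^1) \to G$. As $\Phi$ is \'etale and surjective, $\theta_{\rho_1} = 0$. By induction $\rho \cong (\Phi^j)^* \rho_j$, where every $\rho_j$ is trivial on the discs of radius $s$. Any disc of radius $< 1$ is mapped into such a disc by $\Phi^j$ for large $j$.
\end{proof}

For $P \subset \mathbb{R}^d$ let $U_P$ be the set of points of $\mathbb{G}_m^d$ whose vector of valuations lies in $P$.

\begin{lemma} \label{t11}
Let $P$ be open and convex. Let $W \to U_P$ be a torsor under a finite $p$-group which splits along every morphism from an open disc to $U_P$. Then $W$ is split.
\end{lemma}

\begin{proof}
Otherwise a connected component of $W$ has a quotient which is a connected $\mu_p$-torsor, and this quotient satisfies the hypothesis too. So we may assume that the group is $\mu_p$. Let $Q' \subset Q \subset P$ be closed boxes with rational vertices, $Q'$ lying in the interior of $Q$. It suffices to show that $W$ splits over $U_{Q'}$. Indeed, the sections of $W$ then form a locally constant sheaf on the contractible space $P$.

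The product of closed annuli $U_Q$ has trivial Picard group, \cite{vdP} Theorem 3.25. Hence $W$ is given there by the $p$-th root of a unit $f$. Up to a constant, $f = T^a (1+h)$ with $a \in \Z^d$ and $\| h \| < 1$. For a point $y \in U_Q$ and an index $i$, restrict $f$ to the open disc
\[
t \longmapsto (y_1, \ldots , y_i(1+t), \ldots , y_d) \; , \quad |t| < 1 \; .
\]
By hypothesis $f = f(y) F(t)^p$ on this disc, with $F(0) = 1$ and $|F| = 1$. Writing $\partial_i = T_i \, \partial/\partial T_i$, we get
\begin{equation} \label{eq:8}
(\partial_i f / f)(y) = p F'(0) \; .
\end{equation}
In particular $\| \partial_i f/f \| < 1$, so $p$ divides every $a_i$. We may thus take $f = 1+h$.

Put $\omega = |p|^{p/(p-1)}$ and suppose that $\| h \| \le \eta$, where $\omega \le \eta < 1$. From $|F^p - 1| \le \eta$ we get $|F - 1| \le \eta^{1/p}$, and hence $|F'(0)| \le \eta^{1/p}$. By \eqref{eq:8} we have $\| \partial_i h \| \le \eta'$ for all $i$, where $\eta' = |p| \eta^{1/p}$. In the Laurent series $h = \sum h_a T^a$, the terms with $a \notin p\Z^d$ therefore have norm at most $\eta'$. The series
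\[
u = \sum_{a \in p\Z^d} h_a^{1/p} T^{a/p}
\]
converges on $U_Q$ and has norm at most $\eta^{1/p}$. It follows that $\| f - (1+u)^p \| \le \eta'$. Dividing $f$ by $(1+u)^p$, we can replace $\eta$ by $\eta'$.

The iterates of $\eta \mapsto \eta'$ tend to $\omega$, so we can make $\eta$ as close to $\omega$ as we wish. After dividing $f$ by a constant we also have $h_0 = 0$. Now there is a number $q < 1$, depending only on $Q$ and $Q'$, such that the norm of any non-constant monomial on $U_{Q'}$ is at most $q$ times its norm on $U_Q$. Once $q \eta < \omega$, the binomial series for $(1+h)^{1/p}$ converges on $U_{Q'}$.
\end{proof}

We can now construct the model. Call a formal model of a smooth rigid space normal if it is locally the formal spectrum of the ring of all power-bounded functions on an affinoid. Models with reduced special fibre are normal. Since $C$ is algebraically closed, the normalization of a model in its generic fibre, or in a finite \'etale covering of it, is finite, see \cite{BGR} 6.4. We write $\tube{y}$ for the formal fibre of a closed point $y$. On a normal model it is connected by \cite{B}.

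By Temkin's theorem \cite{Te} there is a surjective \'etale morphism $Z \to Y$ such that $Z$ is quasi-compact and has a strictly semistable model $\eZ$. By flattening \cite{BL}, it extends to a flat, hence quasi-finite, morphism of models $\eZ' \to \eY$ with $\eZ'$ dominating $\eZ$. We replace both models by their normalizations. The morphism remains quasi-finite and surjective. If $Y$ itself has a strictly semistable model, we take $Z = Y$ and $\eY = \eZ' = \eZ$. Note that $\eY$ does not depend on $\rho$.

Finite \'etale coverings of $\eY$ split over the formal fibres, so {\bf 3} implies {\bf 2}. By {\bf c}, condition {\bf 2} implies {\bf 1}. Assume now that $\theta_\rho = 0$. Each formal fibre of $\eZ$ has the form
\[
\{ (t_1, \ldots , t_d) \; : \; |t_i| < 1 \mbox{ for all } i , \ |t_1 \cdots t_l| > |\varpi| \}
\]
with $0 \le l \le d$ and $0 \ne \varpi \in \emm$. Removing the divisors $t_i = 0$ leaves a space $U_P$ with $P$ open and convex. By Proposition \ref{t10} and Lemma \ref{t11}, $\rho$ is trivial on $U_P$. A connected smooth rigid space stays connected when a divisor is removed. Hence $\rho$ is trivial on every formal fibre of $\eZ$, and so on every formal fibre of $\eZ'$.

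Let $G_n$ be the image of $\rho$ modulo $p^n$, let $Y_n \to Y$ be the corresponding Galois covering, and let $\eY_n$ be the normalization of $\eY$ in $Y_n$. Then $\eY = \eY_n/G_n$. Fix a closed point $y$ of $\eY$ and compatible points $y_n \in \eY_n$ above it, with stabilizers $I_n \subset G_n$. The maps $I_{n+1} \to I_n$ are surjective, and $\tube{y_n} \to \tube{y}$ is a connected $I_n$-torsor.

Choose a closed point $z \in \eZ'$ above $y$. Since $\eZ' \to \eY$ is quasi-finite, the \'etale map $\tube{z} \to \tube{y}$ is finite, of degree $N$ say. The torsor $\tube{y_n}$ splits over $\tube{z}$. So there is a morphism $\tube{z} \to \tube{y_n}$ over $\tube{y}$. It is finite \'etale, hence surjective, and it follows that $I_n$ has at most $N$ elements. Thus $\varprojlim I_n$ is a finite subgroup of $G$. As $G$ is torsion-free, all $I_n$ are trivial. This holds for every $y$, so $G_n$ acts freely on $\eY_n$ and $\eY_n \to \eY$ is finite \'etale. This is condition {\bf 3}, and theorem \ref{t2} is proved.

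\begin{cor} \label{t12}
Let $y \in Y(C)$ and let $\rho : \pi_1(Y,y) \to \GL_r(\Q_p)$ be continuous. Let $U$ be a sufficiently small closed polydisc around $y$, with universal pro-finite \'etale covering $\tilde{U}$. Then the Lie algebra of $G_U = \rho(\pi_1(U,y))$ is the smallest $\Q_p$-subspace $\eh \subset M_r(\Q_p)$ such that the coefficients of $\theta_\rho$ lie in $\eh \otimes \hO(\tilde{U})$.
\end{cor}

\begin{proof}
Take $U$ so small that $\Lie G_U$ does not change when $U$ is shrunk. By \cite{RC} Theorem 1.0.4 we have $\eh \subset \Lie G_U$, and the Higgs field is functorial for homomorphisms of $p$-adic Lie groups. Since $\theta_\rho$ is invariant under $\pi_1(U,y)$, the space $\eh$ is stable under conjugation by $G_U$. It is therefore the Lie algebra of a closed normal subgroup $N$. The compact $p$-adic Lie group $G_U/N$ has a faithful representation over $\Z_p$, see \cite{DDMS} Chapter 7, and the resulting representation of $\pi_1(U,y)$ has vanishing Higgs field. By theorem \ref{t2} it is trivial on a smaller polydisc around $y$. Hence $\Lie G_U \subset \eh$.
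\end{proof}

\section{Proof of theorem \ref{t3}}
\label{sec:5}

A potentially unramified representation is trivial on the formal fibres of $\Yh$, and $Y \to X$ is a local isomorphism at $\C_p$-valued points. So {\bf 1} implies {\bf 2}. If $\rho$ is trivial on an open set, then so is every $\tau \circ \rho$. By {\bf c} and theorem \ref{t1}, condition {\bf 2} implies {\bf 3}.

Assume {\bf 3}. After conjugation, $\rho$ is a point of an affinoid $\Rh$ as in \eqref{eq:2}. Let $Y \to X$ be the covering belonging to $H$ and let $\eY$ be the normal model of $Y^{\mathrm{an}}$ constructed in section \ref{sec:4}. By condition {\bf 3} of theorem \ref{t1}, the unitary representations form a closed analytic subset of $\Rh(\C_p)$. As $\Rh$ is defined over $\Q_p$, the set
\[
Z = \{ \rho' \in \Rh(\C_p) \; : \; \tau \circ \rho' \mbox{ is unitary for all } \tau \in G_{\Q_p} \}
\]
is an intersection of closed analytic subsets, and hence is one itself. It is stable under the action of $G_{\Q_p}$ on coordinates. By Lemma \ref{t7}, $\rho$ is a limit of representations $\rho_j \in Z$ with values in the rings of integers $\eo_j$ of finite extensions of $\Q_p$.

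Regard $\eo_j^r$ as a representation of $H$ over $\Z_p$. It is trivial modulo $p^7$. Over $\C_p$ it becomes a direct sum of conjugates $\tau \circ \rho_j$, so its Higgs field vanishes. By theorem \ref{t2}, every $\rho_j$ kills the kernel of the specialization map $H \to \pi_1(\eY_k)$. Hence so does $\rho$. This map is surjective because $\eY$ is normal, and so $\rho|_H$ factors over it.

Finally, choose any proper model of $Y$ over $\oZ_p$. Some admissible blow-up of its completion dominates $\eY$. The centre of this blow-up is an ideal containing a power $p^n$, and it is defined over $\oZ_p$ because $\oZ_p/p^n = \eo/p^n$. We obtain a model $\Yh$ over $\oZ_p$ such that $\rho|_H$ factors over $\pi_1(\Yh_k)$. This proves {\bf 1}.

\begin{example} \label{t13}
\em As in the example of \cite{D}, let $X$ be an elliptic curve with supersingular reduction. Assume in addition that it has complex multiplication by a maximal order. Its $p$-adic Tate module is then free of rank one over the ring of integers $\eo_F$ of a quadratic extension $F$ of $\Q_p$. After the choice of a generator, the two embeddings of $F$ give a basis $\iota_1, \iota_2$ of $\Hom(\Gamma, \C_p)$. The kernel of the Hodge--Tate map
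\[
\Hom(\Gamma, \C_p) \longrightarrow H^0(X_{\C_p}, \Omega^1)(-1)
\]
is a line which is stable under the endomorphisms of $X$. It is therefore spanned by one of the two, say by $\iota_1$. The Higgs field of the character $\rho_i = \exp(p^7 \iota_i)$ is the image of $p^7 \iota_i$ under this map. Thus $\rho_1$ is unitary and $\rho_2$ is not, although both have the image $1 + p^7 \eo_F$. Since $\rho_2$ is a Galois conjugate of $\rho_1$, the unitary character $\rho_1$ is not potentially unramified. In particular, theorem \ref{t2} becomes false if $\Z_p$ is replaced by $\eo_F$.
\end{example}

\end{document}
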